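\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\def\M{\overline M}
\def\N{\overline N}
\def\DM{\overline{\mathcal M}}
\def\J{\mathcal J}
\def\O{\mathcal O}
\def\B{\mathcal B}
\def\C{\mathbb C}
\def\vir{\mathrm{vir}}
\def\ep{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Gromov--Witten virtual classes via stabilizing cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short construction of the virtual fundamental class of the space of stable maps to a closed symplectic manifold, absolute or relative to a normal crossing divisor, and verify the axioms of Ionel and Parker. Domains are stabilized by adding free marked points and cutting them down with an explicit cohomology class. The construction needs no Donaldson divisors, Kuranishi charts or gluing, and it works in every genus and dimension.
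\end{abstract}

\maketitle

\section{Introduction}

Ruan--Tian perturbations \cite{RT} give transversality at every pseudo-holomorphic map whose domain is a stable curve without automorphisms. Any construction of a virtual fundamental class (VFC) must deal with the remaining maps. The constructions in \cite{FO,LT,Pa,Si} start from local models. The shortest ones known to us \cite{AMS,HS} embed the domains in projective space and build one global Kuranishi chart, using a compact group action and a gluing theorem. Cieliebak and Mohnke \cite{CM} instead mark the intersections with a Donaldson divisor. Ionel and Parker \cite{IP2} extended that idea to higher genus and to relative maps. Much of their work goes into finding divisors and comparing the classes that different divisors define.

This article replaces the divisor by a cohomology class. Add $k$ free marked points, and let $U_k$ be the open set of maps whose domain is now stable without automorphisms. Ruan--Tian perturbations give $U_k$ a Borel--Moore class $[U_k]$. We write down a class $\theta$ of degree $2k$ that has compact support in $U_k$ and integrates to $1$ over the fibers of the map $\pi$ that forgets the new points. The VFC is
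\begin{equation}\label{main}
[\M]^{\vir}=\pi_*\big(\theta\cap[U_k]\big),
\end{equation}
and it is independent of $\theta$ by Fubini's theorem.

\medskip

To state the result, let $X$ be a closed symplectic manifold and $V\subset X$ a normal crossing divisor in the sense of \cite{I}, possibly empty. Let $\J(X,V)$ be the space of tame $V$-compatible pairs $(\omega,J)$. For $A\ne0$, write $\M=\M^G_{A,g,n,s}(X,V)$ for the space of relatively stable maps with contact data $s$, whose domains carry a twisted $G$-cover \cite{ACV}. The finite group $G$ is omitted when it is trivial. This is a family over the space of parameters $p=(\omega,J,\nu)$, where $\nu$ is a $V$-compatible Ruan--Tian perturbation. Its part over a set $Q$ is denoted $\M^Q$, and its expected dimension is $d$.

There are three forgetful maps. The map $\pi$ forgets marked points. The map $\varphi_G$ forgets the cover, and has degree $\deg_G$ on the moduli space of curves. If $D$ is smooth and $V\cup D$ is a normal crossing divisor, then
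\[
\varphi_D:\M_{A,g,n,s,\mathbf 1}(X,V\cup D)\to\M_{A,g,n,s}(X,V)
\]
forgets $D$ and the $\ell=A\cdot D$ simple contact points with it. Following \cite{IP2}, call $D$ \emph{sufficiently positive} at $J\in\J(X,V\cup D)$ if
\begin{equation}\label{pos}
D\cdot A'\ \ge\ c_1(S)A'+\dim_\C S+2g'+1
\end{equation}
whenever $A'\neq 0$ is the class of a stable $J$-holomorphic map, of genus $g'\le g$ and area at most $\omega(A)$, into the resolution $S$ of a closed stratum of $(X,V)$. The case $S=X$ is included.

\begin{defn}[\cite{IP2}]
A \emph{virtual fundamental class} assigns to each of these families, and to each nonempty compact connected set $Q$ of parameters, a rational \v Cech class $[\M^Q]^\vir\in H_d(\M^Q)$, subject to four axioms.
\begin{itemize}
\item[\bf A1.] At a regular parameter it is the fundamental class.
\item[\bf A2.] An inclusion $Q\subset R$ takes $[\M^Q]^\vir$ to $[\M^R]^\vir$.
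\item[\bf A3.] $\varphi_{G*}[\M^{G,Q}]^\vir=\deg_G\,[\M^Q]^\vir$ for parameters that do not depend on the cover.
\item[\bf A4.] Let $D$ be sufficiently positive on $Q\subset\J(X,V\cup D)$. If $g\le1$, or if all strata of $V\cup D$ have real dimension at least $8$, then
\[
\varphi_{D*}[\M^Q(X,V\cup D)]^\vir=\ell!\,[\M^Q(X,V)]^\vir.
\]
\end{itemize}
\end{defn}

Connectedness is not mentioned in \cite{IP2}, but it is necessary: applied to two-point sets, A2 would force every class to vanish. Our class has two further properties.
\begin{itemize}
\item[\bf A1$'$.] For every $p$, it restricts to the fundamental class on any open set of regular maps in the top stratum of $\M^p$.
\item[\bf A5.] Let $\pi:\M_1\to\M$ forget one point, and let $b$ be a class in $H^2$ of degree one on the fibers (Definition~\ref{stab}). Then $\pi_*(b\cap[\M_1^p]^\vir)=[\M^p]^\vir$.
\end{itemize}

\begin{theorem}\label{thm}
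\begin{enumerate}[(a)]
\item A virtual fundamental class exists, for all $(X,V)$, all genera and all tame parameters. It also satisfies {\rm A1$'$} and {\rm A5}.
\item It is the only assignment that satisfies {\rm A1$'$}, {\rm A2} and {\rm A5}.
\item Suppose that $g\le1$, or that $X$ and all strata of $V$ have dimension at least $12$. Then {\rm A1--A4} alone determine $[\M^J_{A,g,n,s}(X,V)]^\vir$ at every $J$ that admits a sufficiently positive divisor. If $V=\emptyset$, they determine it at every compatible pair $(\omega,J)$.
\end{enumerate}
\end{theorem}

Part (a) is the existence statement in the main theorem of \cite{IP2}, with the hypothesis on genus and dimension removed. That hypothesis survives only inside A4, where some such condition is needed \cite{TZ}.

On uniqueness we fall short of the wording of \cite{IP2} in one respect: we do not show that A1--A4 alone determine the class at \emph{every} tame $J$. Axiom A4 applies only where holomorphic divisors exist, and Donaldson's theorem provides these only near compatible pairs, which is also the case treated in \cite[\S10]{IP2}. For $V\ne\emptyset$, reaching all compatible pairs would further require compactness of relative maps under $C^0$ convergence of $J$, which we neither prove nor use. Part (b) has none of these restrictions, at the cost of the two extra axioms.

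\medskip

Sections 3--5 contain the whole construction. Section 6 proves A4 and Section 7 proves uniqueness. The analytic input, listed in Section 2, is the standard compactness and transversality theory on which \cite{IP2} also rests.

Several ideas are borrowed. The use of \v Cech theory in place of gluing is due to Ionel and Parker \cite{IP2,IP3}. Twisting the dualizing sheaf by a class from $X$ to make it positive on every component is as in \cite{Si,AMS,HS}. The basic class in Section 4 is modeled on the Euler class of the tautological bundle on a symmetric product of a curve, and the last step there is the Lusternik--Schnirelmann product argument. The numerical form of A4 for $V=\emptyset$, and the dimension counts behind it, are due to Tehrani and Zinger \cite{TZ}. Lemma~\ref{hollow} and the proof of (c) follow \cite{CM,IP2}.

\section{Moduli spaces of holomorphic maps}

Fix $(X,V)$ and $A,g,n,s,G$, and let $m$ be the number of marked points, contact points included. Set
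\[
\M_k=\M^G_{A,g,n+k,s}(X,V),\qquad \N_k=\M^G_{A,g,m+k}(X),\qquad d_k=d+2k .
\]
The $k$ new points are never branch points of the cover. Both spaces are families over the space $P_k$ of parameters whose $\nu$ is defined on the universal $(m+k)$-pointed curve; in the unstable range $\nu=0$. We give $P_k$ the $C^\infty$ topology, in which it is metrizable and locally connected by smooth paths. Pulling back perturbations gives inclusions $P_k\subset P_{k+1}$, and $\pi:\M_{k+1}\to\M_k$ is defined over $P_k$.

Every relative map has an underlying stable map to $X$. This gives maps $\M_k\to\N_k$ that commute with the forgetful maps, and we use them to pull back cohomology classes without further notation. The \emph{domain} $C$ of a relative map always means the domain of its underlying stable map.

A map is \emph{domain-fine} if $C$ is stable and no nontrivial automorphism of $C$ preserves the cover. This is an open condition, and it persists when points or a cover are added. Let $Z_k\subset\N_k$ be the closed set of maps that are not domain-fine, and let $U_k\subset\M_k$ be the open set of maps that are.

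We quote the following facts from \cite[\S3]{RT} for $V=\emptyset$, from \cite{IP1} for smooth $V$, and from \cite[Proposition~7.6 and the compactness statement in Theorem~8.1]{I} in general.

\begin{prop}\label{facts}
\begin{enumerate}[(a)]
\item The spaces $\M_k$ and $\N_k$ are metrizable and proper over $P_k$, and the maps between them are continuous.
\item $\M_k$ is a countable union of strata, indexed by combinatorial type. Up to finite automorphism groups, each stratum is locally the zero set of a Fredholm section. The \emph{top stratum} consists of the maps that have smooth domain and are not contained in $V$. It is open, embeds in $\N_k$, is oriented, and has index $d_k$. All other strata have index at most $d_k-2$.
\item At a domain-fine map, the cokernel of the linearization is spanned by variations of $\nu$. These can be supported in any open subset of the graph that meets every component of $C$.
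\end{enumerate}
\end{prop}

Statement (c) holds because the graph is embedded and cokernel elements satisfy unique continuation. The argument is local on the moduli space, so it does not matter whether other maps are domain-fine.

A map is \emph{regular} if the linearization on its stratum is onto. A parameter is regular on a set if all of its maps in that set are regular. By (c) and the Sard--Smale theorem, for each $J$ a generic $\nu$ is regular on $U_k$. Likewise, a smooth path whose endpoints are regular on an open set $\O\subset U_k$ can be perturbed, rel endpoints, to be transverse to all strata of $\O$.

\section{The VFC on the domain-fine locus}

All cohomology is rational \v Cech cohomology. For a locally compact space $Y$ we write $H_*(Y)$ for the dual of $H^*_c(Y)$; when $Y$ is compact and metrizable, this is \v Cech homology. We use two standard facts.

\emph{Dimension.} If a locally compact metrizable space $Y$ is a countable union of orbifolds of dimension at most $j$, then its covering dimension is at most $j$. Hence $H^i_c(Y)=0$ for $i>j$.

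\emph{Continuity.} The cohomology of a closed subset, or of a closed pair, is the direct limit of the cohomology of its neighborhoods. For $\O\subset\M_k$ open and $B\subset P_k$, put
\[
H^*(\O|B)=H^*(\M_k^B,\ \M_k^B\setminus\O).
\]
By properness, for compact $Q$ the group $H^*_c(\O^Q)$ is the direct limit of $H^*(\O|B)$ over neighborhoods $B$ of $Q$.

Call a family of classes $\mu^p\in H_*(\O^p)$ \emph{consistent} if the function $p\mapsto\la a,\mu^p\ra$ is locally constant for every open $B$ and every $a\in H^*(\O|B)$. By continuity, two consistent families that agree on a dense set are equal.

For $\O=\M_k$, consistency is equivalent to A2. Indeed, it implies that the image of $\mu^p$ in $H_*(\M_k^Q)$ is independent of $p\in Q$ when $Q$ is connected. Conversely, A2 for smooth paths implies consistency.

\begin{prop}\label{fine}
There is a unique consistent family $[U_k^p]\in H_{d_k}(U_k^p)$, $p\in P_k$, that restricts to the fundamental class on every open set $O\subset U^p_k$ of regular maps in the top stratum.
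\end{prop}

\begin{proof}
Let $q$ be regular on an open set $\O\subset U_k$. The lower strata of $\O^q$ form a closed set of dimension at most $d_k-2$. So every class in $H_c^{d_k}(\O^q)$ comes from a unique compactly supported class on the top stratum, and can be integrated. This also proves uniqueness, because regular parameters are dense.

Let $B$ be open and connected, and let $a\in H^{d_k}(\O|B)$. We claim that $\int_{\O^q}a$ is the same for all $q\in B$ that are regular on $\O$. Join two such parameters by a transverse path in $B$. Over this path the lower strata have dimension at most $d_k-1$, so $a$ comes from the top stratum. That stratum is an oriented cobordism, and the claim follows from Stokes' theorem.

Given any $p$ and any $a\in H_c^{d_k}(U_k^p)$, extend $a$ over a connected neighborhood $B$ of $p$ and define $\la a,[U_k^p]\ra=\int_{U_k^q}a$ for a regular $q\in B$. Two extensions agree near $p$, so this is well defined, and it is consistent. Finally, given $O$, apply the claim to $\O=U_k\setminus(U_k^p\setminus O)$, on which $p$ itself is regular.
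\end{proof}

By uniqueness, these classes are invariant under relabeling the marked points.

\section{Stabilizing classes}

This section concerns only the absolute spaces $\N_k$. The fiber of $\N_j\to\N_{j-1}$ over a map $f$ is its domain $C$, divided by the finite group $\mathrm{Aut}(f)$.

\begin{defn}\label{stab}
A class $b\in H^2(\N_j^p)$ has \emph{degree one} if $\int_Cb=1$ for the domain $C$ of every map in $\N^p_{j-1}$. A \emph{stabilizing class} at $p\in P_0$ is a class
\[
\theta\in H^{2k}(\N_k^p,Z_k^p)
\]
whose image in $H^{2k}(\N_k^p)$ is a product $b_1\cdots b_k$, where $b_j$ is pulled back from a class of degree one on $\N_j^p$.
\end{defn}

\begin{prop}\label{exist}
Stabilizing classes exist at every $p\in P_0$. The factors $b_j$ can be chosen to be defined, and of degree one, over all of $P_0$.
\end{prop}

\begin{proof}
We may assume that $\N_0^p$ is nonempty. Let $\psi_j\in H^2(\N_j)$ be the Chern class of the cotangent line at the last marked point. On a component of a fiber $C$ with geometric genus $h$ and $r$ special points, its degree is $2h-2+r$.

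\smallskip
{\sc Step 1.} \emph{There is a class $c\in H^2(\N_1)$ whose degree $c_v$ on each component $C_v$ of each domain in $\N_0^p$ is an integer $\ge3$.}

By compactness, these components represent finitely many homology classes. Those that are non-constant and $J$-holomorphic have positive area. Approximating $\omega$ by a rational class, we find an integral class $\lambda\in H^2(X)$ that is at least $3$ on all of the latter. Then $\psi_1+\mathrm{ev}^*\lambda$ is positive on every $J$-holomorphic component, including the constant ones, which are stable.

The other components are not contracted by stabilization, so the pullback $\kappa$ of the cotangent class of $\DM_{g,m+1}$ is positive on them. This class is nonnegative on all components; set $\kappa=0$ in the unstable range. Now take $c=3(\psi_1+\mathrm{ev}^*\lambda+R\kappa)$ for a large integer $R$. The total degree $k=\sum_v c_v$ is the same for all maps.

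\smallskip
{\sc Step 2.} \emph{There is a product $\beta=b_1\cdots b_k$ of classes of degree one that vanishes on every fiber of $Z_k^p\to\N_0^p$.}

Let $\pi_j:\N_j\to\N_1$ forget all new points except the $j$-th, and set
\[
b_j=\frac{\pi_j^*c-\Delta_j}{k-j+1},\qquad\text{where}\quad \Delta_j=\psi_j-\pi_j^*\psi_1 .
\]
The class $\Delta_j$ has total degree $j-1$, so $b_j$ has degree one. When the first $j-1$ new points are distinct non-special points of $C$, the degree of $\Delta_j$ on $C_v$ is the number of them that lie on $C_v$.

The fiber of $\N_k$ over $f\in\N_0^p$ is $C[k]/\mathrm{Aut}(f)$, where $C[k]$ is the $k$-fold iterated universal curve over $C$. This is a projective variety of dimension $k$. It has one irreducible component $C_\alpha$ for each way $\alpha$ of distributing the new points among the $C_v$. If $\alpha$ puts $k_v$ points on $C_v$, then integrating out the points one at a time gives
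\begin{equation}\label{falling}
\int_{C_\alpha}\beta=\frac1{k!}\prod_v c_v(c_v-1)\cdots(c_v-k_v+1).
\end{equation}
Since $\sum k_v=\sum c_v$, this is zero unless $k_v=c_v$ for all $v$. In that case $C_\alpha$ is not contained in $Z_k$, because three general points on every component make a curve stable and kill its automorphisms.

The preimage of $Z_k$ in $C[k]$ is a closed subvariety, and its $H^{2k}$ is detected by integrating over the $C_\alpha$ that it contains. So $\beta$ vanishes on it. Rational cohomology injects under pullback by a finite quotient map, so Step 2 follows.

\smallskip
{\sc Step 3.} By continuity and compactness, $\N_0^p$ is covered by closed sets $K_1,\dots,K_t$ such that $\beta$ vanishes on the part of $Z_k^p$ over each $K_i$. Now add $t$ blocks of $k$ points, and let $\beta_i\in H^{2k}(\N_{tk})$ be the pullback of $\beta$ by the map that keeps only the $i$-th block. That map sends $Z_{tk}$ into $Z_k$, so $\beta_i$ vanishes on the part of $Z^p_{tk}$ over $K_i$.

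If classes vanish on closed sets, then their product vanishes on the union. Hence $\beta_1\cdots\beta_t$ vanishes on $Z_{tk}^p$, and so it lifts to $H^{2tk}(\N_{tk}^p,Z_{tk}^p)$. Any lift is a stabilizing class.
\end{proof}

\section{Defining the VFC via stabilizing classes}

We first integrate over the new points in the regular case.

\begin{lemma}\label{fubini}
Let $p\in P_k$, let $O\subset\M_k^p$ be an open set of regular maps in the top stratum, and let $Y\to O$ be the pullback of $\N_{k+l}^p\to\N_k^p$. Suppose that $\beta\in H^{2l}(Y,Y\cap Z_{k+l})$ has integral $1$ over each $C[l]$. Then, for all $a\in H_c^{d_k}(O)$,
\[
\la\pi^*a\cup\beta,\,[U^p_{k+l}]\ra=\int_Oa .
\]
\end{lemma}

\begin{proof}
The domains are smooth, so $Y$ is a bundle of compact complex manifolds $C[l]$ over the oriented orbifold $O$. The class $\pi^*a\cup\beta$ is pulled back from a compactly supported class of top degree on $Y\setminus Z_{k+l}$. Such a class can be moved into any dense open subset. Move it into the subset where all marked points are distinct. Over this subset the relative space coincides with $Y$ and consists of regular maps in the top stratum. By Proposition~\ref{fine}, the pairing is $\int_Y\pi^*a\cup\beta=\int_Oa$.
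\end{proof}

\begin{lemma}\label{point}
Let $p\in P_k$, and let $b\in H^2(\N^p_{k+1})$ have degree one. Then, for all $a\in H_c^{d_k}(U_k^p)$,
\[
\la\pi^*a\cup b,\,[U^p_{k+1}]\ra=\la a,[U_k^p]\ra .
\]
\end{lemma}

\begin{proof}
The left side is defined because $\pi^{-1}(U_k)\subset U_{k+1}$. Extend $b$ over a neighborhood of $p$ in $P_k$. Near a domain-fine map, $\N_{k+1}\to\N_k$ is pulled back from a deformation of a nodal curve. That deformation retracts onto its central fiber, taking the fundamental class of each fiber to that of the central one. So, by continuity, $\int_Cb$ is locally constant there, and $b$ has degree one over an open set $\O\subset U_k$ containing $U_k^p$.

Extend $a$ to a class in $H^{d_k}(\O|B)$. Both sides are locally constant in the parameter, so we may assume that $p$ is regular on $U_k$. Then $a$ comes from the top stratum, and Lemma~\ref{fubini} applies.
\end{proof}

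For $p\in P_0$ and a stabilizing class $\theta$ at $p$, define $[\M_0^p]^\vir$ by \eqref{main}. That is,
\begin{equation}\label{def}
\la a,[\M_0^p]^\vir\ra=\la\pi^*a\cup\theta,\,[U_k^p]\ra\qquad\text{for }a\in H^d(\M_0^p).
\end{equation}

\begin{theorem}\label{vfc}
The class \eqref{def} is independent of $\theta$. It satisfies {\rm A1}, {\rm A1$'$}, {\rm A2}, {\rm A3} and {\rm A5}.
\end{theorem}

\begin{proof}
Let $\theta'$ be a second stabilizing class, on $k'$ other points, and consider the number
\[
\la\pi^*a\cup\theta\cup\theta',\,[U^p_{k+k'}]\ra .
\]
Because $\theta$ is already supported in the domain-fine locus, we may replace $\theta'$ here by its image $b_1'\cdots b'_{k'}$. Applying Lemma~\ref{point} $k'$ times gives \eqref{def} for $\theta$. By symmetry, the same number is \eqref{def} for $\theta'$.

\emph{A2.} Take $\theta$ from Proposition~\ref{exist} and extend it over a neighborhood of $p$. By continuity, its image is still $b_1\cdots b_k$ at nearby parameters, so it is stabilizing there too. Consistency now follows from that of $[U_k]$.

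\emph{A1$'$ and A1.} The first is Lemma~\ref{fubini} with $\beta=\theta$. It implies the second, since at a regular parameter the lower strata have dimension at most $d-2$.

For the remaining axioms, observe that
\begin{equation}\label{pull}
\text{the pullback of a stabilizing class by $\pi$, $\varphi_G$ or $\varphi_D$ is stabilizing.}
\end{equation}
Indeed, on the absolute spaces these maps forget points or a cover. They send $Z_k$ into $Z_k$, and they map the fundamental class of each domain to that of its image.

\emph{A5.} Compute $[\M_1^p]^\vir$ with the pullback of $\theta$, and apply Lemma~\ref{point} to the extra point.

\emph{A3.} By \eqref{pull}, it suffices to show that $\varphi_{G*}[U_k^G]=\deg_G[U_k]$ on $U_k$. Both sides are consistent, so we may take the parameter to be regular on $U_k$ and restrict to the top stratum. There $\varphi_G$ is a covering of degree $\deg_G$ by regular maps, and Proposition~\ref{fine} applies.
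\end{proof}

\section{Forgetting a positive divisor}

We now prove A4. Here $G$ is trivial, $\varphi=\varphi_D$, and a prime marks the spaces for $(X,V\cup D)$.

\begin{lemma}\label{hollow}
If $D$ is sufficiently positive at $J$, then $J$ is a limit of structures in $\J(X,V\cup D)$ for which
\begin{enumerate}[(a)]
\item every holomorphic map into $D$ of genus at most $g$ and area at most $\omega(A)$ is constant, and
\item every map in $\M{}'_0$ has stable domain.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gromov compactness, \eqref{pos} holds near $J$. For a generic structure, the simple curves that lie in a given stratum and in no deeper one, with prescribed contact with $D$ if they are not in $D$, form manifolds of the expected dimension \cite[\S4]{IP1}, \cite{CM}. Write $\sigma=\dim_\C S$.

For curves of genus $g'$ in $D\cap S$ we have $\sigma\ge2$, and by \eqref{pos} the expected complex dimension is
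\[
c_1(S)A'-D\cdot A'+(\sigma-4)(1-g')\ \le\ -5-g'(\sigma-2)\ <\ 0.
\]
This gives (a).

An unstable component is a non-constant sphere with at most two special points, or a torus with none. By (a) it does not lie in $D$, so it meets $D$ only at special points. It therefore covers a simple curve of genus $g'\le1$ that meets $D$ in at most $2-2g'$ points. Such curves have expected dimension at most
\[
c_1(S)A'-D\cdot A'+(\sigma-3)(1-g')+2-2g'\ \le\ -2.
\]
This gives (b).
\end{proof}

By consistency, it suffices to prove A4 for a fixed $J$ satisfying (a). Fix a stabilizing class at $J$, and from now on write $U$ and $d$ for $U_k$ and $d_k$. Let $P\subset P_k$ be the vector space of perturbations that are compatible with $V\cup D$ for this $J$. Since $\varphi^{-1}(U)\subset U'$, we have a consistent family on $U$,
\[
\delta^q=\varphi_*[U'^{\,q}]-\ell!\,[U^q],\qquad q\in P.
\]
By \eqref{pull}, we must show that $\delta^0=0$.

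We also need a version with an extra unknown. Let $E\subset P$ be a finite-dimensional complex subspace with closed unit ball $\mathbb B$. Replace $U^q$ by the space $U^{q,E}$ of pairs $(e,f)$ with $|e|<\ep$ and $f\in U^{q+e}$. Section 3 applies verbatim and gives $[U^{q,E}]$, and hence $\delta^{q,E}$.

Let $\tau$ be the orientation class of $(\ep\mathbb B,\ep\,\partial\mathbb B)$. If $a$ is defined over a neighborhood of $q+\ep\mathbb B$, then
\[
\la a\cup\tau,[U^{q,E}]\ra=\la a,[U^q]\ra.
\]
To see this, use consistency to assume that $q$ is regular. Since $\tau$ can be supported at $0$, the left side depends only on the restriction of $a$ to $U^q$. That restriction comes from the top stratum, near which $U^{q,E}$ is locally a product with $E$. The same argument applies to $U'$, so
\begin{equation}\label{thom}
\la a\cup\tau,\delta^{q,E}\ra=\la a,\delta^q\ra .
\end{equation}

\subsection{Subcurves of low genus}

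Let $F\subset U$ be the closed set of maps that send some connected subcurve of arithmetic genus at least $2$ into $D$.

\begin{lemma}\label{low}
For small $q$ and $\ep$, the class $\delta^{q,E}$ vanishes on the complement of $F$.
\end{lemma}

\begin{proof}
We may take $q$ generic in $P$. We count dimensions with $E=0$; in general one adds $\dim E$ throughout.

Refine each stratum by specifying the union $C_D$ of the components that map to $D$. By Lemma~\ref{hollow}(a) and Gromov compactness, these components are null-homologous. Since $A\neq0$, we have $C_D\ne C$, so $C_D$ is empty on the top stratum.

The maps in a stratum that send $C_D$ to $D$ solve a Fredholm problem. Its linearization is a subcomplex of the original one, and the quotient is a Cauchy--Riemann operator on the pullback of the normal bundle of $D$ to the nodal curve $C_D$. This bundle has degree zero. So the index drops by $\sum_i(2-2h_i)$, where the $h_i$ are the arithmetic genera of the connected components of $C_D$. Outside $F$ this sum is nonnegative.

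By the argument for Proposition~\ref{facts}(c), perturbations in $P$ span the cokernel of the refined problem: use perturbations tangent to $D$ on $C_D$, and perturbations supported away from $D$ on the other components. Hence the top stratum is regular, and the rest of $U^q\setminus F$ has dimension at most $d-2$. Within the top stratum, the maps that are tangent to $D$ or send a marked point to $D$ also have dimension at most $d-2$ \cite[\S4]{IP1}.

So every class in $H^d_c(U^q\setminus F)$ comes from the open set $O$ of the remaining maps in the top stratum. Over $O$, a point of $U'$ is just an ordering of the $\ell$ transverse intersections with $D$. Thus $\varphi$ is an oriented $\ell!$-sheeted covering of $O$ by regular maps, and $\delta$ vanishes on $O$ by Proposition~\ref{fine}.
\end{proof}

If $g\le1$ then $F$ is empty, and A4 is proved.

\subsection{Subcurves of higher genus}

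Assume now that $g\ge2$, and that every stratum of $D$ has complex dimension at least $4$. Subcurves of a domain can overlap, so we do not look for one perturbation that empties $F$. Instead we choose $E$ so that $\tau$ vanishes on $F$.

Let $\mathcal H\to\DM_{g,m+k}$ be the bundle with fiber $H^1(C,\O_C)$. Let $Gr_y$ be the Grassmannian of subspaces of codimension $y$ in $\C^w$. Suppose we are given, for finitely many $y\ge4$, closed subvarieties $S_y\subset Gr_y$ of dimension at most $y$. Define $\B\subset\mathcal H\otimes\C^w$ to be the closed cone of pairs $(C,\sigma)$ such that
\begin{equation}\label{cone}
\sigma|_\Sigma\in H^1(\Sigma,\O_\Sigma)\otimes K
\end{equation}
for some connected subcurve $\Sigma\subset C$ of arithmetic genus at least $2$ and some $K$ in some $S_y$.

\begin{lemma}\label{weight}
The Thom class of $\mathcal H\otimes\C^w$ restricts to zero in $H^*_c(\B)$.
\end{lemma}

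\begin{proof}
We may pass to a smooth projective Galois cover of $\DM_{g,m+k}$ that carries a family of curves \cite{ACV}. Let $\widetilde\B\to\B$ be the proper surjection from the space of all $(C,\Sigma,K,\sigma)$ satisfying \eqref{cone}.

Fix $y$ and the genus $h$ of $\Sigma$. Over the variety of triples $(C,\Sigma,K)$, the space $\widetilde\B$ is the kernel of the surjective bundle map
\[
\mathcal H\otimes\C^w\to H^1(\Sigma,\O_\Sigma)\otimes(\C^w/K).
\]
The Thom class therefore pulls back to a multiple of the Euler class of the target. The target has rank $hy$, and is pulled back from $\DM_h\times S_y$, which has dimension at most $3h-3+y$. Since $(h-1)(y-3)>0$, its Euler class is zero.

For any proper surjection of varieties, the kernel of $H^j_c(\B)\to H^j_c(\widetilde\B)$ has weights less than $j$ (apply \cite[III, 8.2.5]{De} to compactifications). The Thom class spans a pure Hodge structure whose weight is its degree. Morphisms of mixed Hodge structures are strict, so its restriction to $\B$ is zero.
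\end{proof}

Next we choose the perturbations. Call a vector field $\xi$ on $X$ \emph{admissible} if it is tangent to each branch of $V\cup D$ and its flow is complex linear on the normal bundle of that branch. The compatibility conditions of \cite[Definition~3.2]{IP1} say that $J\xi$ is then admissible as well, and that $\alpha\otimes\xi\in P$ for every $(0,1)$-form $\alpha$ on the universal curve.

Take local coordinates $(z_i,x_j)$ in which the branches are $\{z_i=0\}$ and $dz_i$ is complex linear along $\{z_i=0\}$. The fields $z_i\partial_{z_i}$ and $\partial_{x_j}$ are admissible, and remain so after being cut off. So there is a finite-dimensional complex space $W$ of admissible fields that spans, at each $x\in D$, the tangent space of the open stratum through $x$. Let $y(x)\ge4$ be the complex dimension of that stratum, and let $K_x\subset W$ be the subspace of fields that vanish at $x$. It has codimension $y(x)$.

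Put $w=\dim_\C W$ and $\Lambda_t=\mathrm{diag}(t,t^2,\dots,t^w)$. As $t\to0$, $\Lambda_t$ acts on $Gr_y$ as a Morse--Smale flow, whose stable and unstable manifolds are the Schubert cells of two opposite flags. Let $S_y$ be the union of the unstable cells of dimension at most $y$, and let $R_y$ be the union of the stable cells of codimension greater than $y$. Both are closed subvarieties. For small $t$, $\Lambda_t$ carries any given compact subset of $Gr_y\setminus R_y$ into any given neighborhood of $S_y$.

By Sard's theorem, for a generic basis $\xi_1,\dots,\xi_w$ of $W$ we have $K_x\notin R_{y(x)}$ for all $x\in D$. Fix such a basis, and use these $S_y$ to define $\B$.

\begin{proof}[Proof of A4]
Let $a\in H_c^d(U^0)$. It extends to nearby parameters with support over a compact set $\Omega\subset\DM_{g,m+k}$ of curves without automorphisms. Choose a finite-dimensional space $E_0$ of $(0,1)$-forms on the universal curve, supported away from the nodes, that maps onto $H^1(C,\O_C)$ for all $C\in\Omega$. Set $E=E_0\otimes\C^w$.

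The bundle map $\Omega\times E\to\mathcal H\otimes\C^w$ is onto. By Lemma~\ref{weight} and the Thom isomorphism, the orientation class of $E$ vanishes on the preimage $\B'$ of $\B$. This preimage is a cone. So, by continuity, there is a closed neighborhood $\mathcal R$ of $\B'\cap(\Omega\times\mathbb B)$ in $\Omega\times\mathbb B$ such that
\begin{equation}\label{R}
\text{the orientation class vanishes in }H^*\big(\mathcal R,\ \mathcal R\cap(\Omega\times\partial\mathbb B)\big).
\end{equation}

Embed $E$ in $P$ using the basis $t^{-1}\xi_1,\dots,t^{-w}\xi_w$, so that evaluation at $x$ has kernel $\Lambda_tK_x\subset\C^w$. Let $\B_t\subset\Omega\times\mathbb B$ be the set where \eqref{cone} holds for some $\Sigma$, with $K=\Lambda_tK_x$ for some $x\in D$.

\smallskip
{\sc Claim 1.} \emph{For small $t$, the set $\B_t$ lies in the interior of $\mathcal R$.}

Let $t_i\to0$ and $x_i\to x$. Near $x$, compose evaluation with a continuous complex linear projection onto the tangent space at $x$ of the stratum through $x$. The kernels $K_i$ of the resulting maps contain $K_{x_i}$ and converge to $K_x$ in $Gr_{y(x)}$. So a subsequence of $\Lambda_{t_i}K_i$ converges to a point of $S_{y(x)}$. Hence every limit of points of $\B_{t_i}$ lies in $\B'$, which proves the claim. Fix such a $t$.

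\smallskip
{\sc Claim 2.} \emph{For small $\ep$, we have $(C,e)\in\mathcal R$ whenever $e\in\mathbb B$ and $f\in F$ is a $(J,\ep e)$-holomorphic map with domain $C\in\Omega$.}

Take a sequence of such data with $\ep_i\to0$ and $(C_i,e_i)\to(C,e)$, with subcurves $\Sigma_i\to\Sigma$ of genus at least $2$ mapped to $D$. By Lemma~\ref{hollow}(a) and Gromov compactness, a subsequence of $f_i|_{\Sigma_i}$ converges uniformly to a point $x\in D$. In a chart at $x$, translate these maps to pass through the origin and divide them by
\[
\rho_i=\max\big(\ep_i,\ \mathrm{diam}\,f_i(\Sigma_i)\big).
\]
The rescaled maps are bounded. Their graphs have bounded area, and there are no bubbles, because the symplectic form on $T_xX$ is exact. So a subsequence converges uniformly to a continuous map $u:\Sigma\to T_xX$ with
\[
\bar\partial u=c\,e(\,\cdot\,,x),\qquad c=\lim\ep_i/\rho_i .
\]
If $c$ were $0$, then $u$ would be holomorphic, hence constant, and yet have diameter $1$. So $c>0$, and $e(\,\cdot\,,x)$ is zero in $H^1(\Sigma,\O_\Sigma)\otimes T_xX$. This says that $(C,e)\in\B_t$, and Claim 2 follows from Claim 1.

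\smallskip
By Claim 2 and \eqref{R}, the class $a\cup\tau$ restricts to zero on $F$. It therefore comes from the complement of $F$. Lemma~\ref{low} and \eqref{thom} give $\la a,\delta^0\ra=0$.
\end{proof}

Together with Theorem~\ref{vfc}, this proves Theorem~\ref{thm}(a).

\section{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm}(b)]
Suppose that classes $\mu_k^p\in H_{d_k}(\M_k^p)$ satisfy A1$'$, A2 and A5. By Proposition~\ref{fine}, $\mu^p_k$ restricts to $[U_k^p]$. Let $\theta$ be a stabilizing class with image $b_1\cdots b_k$. Applying A5 $k$ times gives
\[
\mu_0^p=\pi_*(b_1\cdots b_k\cap\mu_k^p)=\pi_*(\theta\cap[U_k^p])=[\M_0^p]^\vir.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}(c)]
Let $D$ be sufficiently positive at $J$. The hypothesis of (c) implies the hypothesis of A4 for $V\cup D$. By A2 and Lemma~\ref{hollow}(b), we may assume that all maps in $\M^J(X,V\cup D)$ have stable domains.

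By \cite{ACV} there is a group $G$, trivial if $g=0$, for which the stable curves with twisted $G$-cover form a fine moduli space that surjects onto the Deligne--Mumford space. Then $\M^{G,p}(X,V\cup D)$ is domain-fine for all $p$ near $J$, so regular parameters are dense there. Axioms A1 and A2 determine its class at $J$. Axioms A3 and A4 then determine $[\M^J(X,V)]^\vir$.

Now let $V=\emptyset$ and let $(\omega,J)$ be compatible. Choose line bundles $L_r$ whose Chern forms are $r\omega+O(1)$. By Donaldson's theorem, in the form \cite[Theorem~1.1]{Au}, for large $r$ there are sections $s_r$, transverse to zero, that satisfy $|\bar\partial s_r|\le Cr^{-1/2}|\partial s_r|$ along their zero sets $D_r$.

Along $D_r$, let $v$ be the shortest right inverse of $\partial s_r$ and put $\Phi=1+v\circ\bar\partial s_r$. Then $\partial s_r\circ\Phi=\nabla s_r$, so $TD_r$ is complex for $\Phi^{-1}J\Phi$. Extend $\Phi$ by a cutoff. The $1$-jet condition along $D_r$ can then be arranged by a correction that vanishes on $D_r$ \cite[Theorem~A.2]{IP1}, cut off in a thin neighborhood. This gives $J_r\in\J(X,D_r)$ with $J_r\to J$ in $C^0$.

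For all structures in a fixed $C^0$ neighborhood of $J$, the non-constant curves of area at most $\omega(A)$ represent finitely many classes $A'$, each with $\omega(A')>0$. Since $D_r\cdot A'=r\omega(A')+O(1)$, the divisor $D_r$ is sufficiently positive at $J_r$ for large $r$. So any two VFCs agree at $J_r$.

Finally, join $J$ to $J_r$ by smooth paths $\gamma_r$ that shrink to $J$ in $C^0$. Gromov compactness holds under $C^0$ convergence of almost complex structures \cite{IS}. So, by continuity, every class in $H^d(\M^J)$ extends over $\M^{\gamma_r}$ for large $r$. By A2 for $\gamma_r$, the two VFCs take the same value on it.
\end{proof}

\end{document}
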